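\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uX}{\underline{X}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oH}{\overline{H}}

\begin{document}

\title{Ergodic problem and homogenization for nonconvex contact Hamilton-Jacobi equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the first-order or viscous contact Hamilton-Jacobi equation
\[
w_t-\nu\Delta w+H(x,w,w_x)=0,\qquad x\in\R^n,\quad \nu\geq0,
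\]
where $H=H(x,u,p)$ is random with a finite range of dependence in $(x,u)$. The Hamiltonian is coercive in $p$ and Lipschitz in $u$. It need not be convex in $p$ or monotone in $u$, and the medium may pin the solution. We prove two results in every dimension: 1. Solutions with affine initial data have a deterministic asymptotic speed. 2. The equation with Hamiltonian $H(x/\eps,u/\eps,p)$ homogenizes in probability. In particular, the quenched Kardar-Parisi-Zhang equation has a velocity at every driving force, including the depinning threshold.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\geq1$ and $\nu\geq0$. Let $H=H(x,u,p,\omega)$ be a random $C^1$ function on $\R^n\times\R\times\R^n$, called a random contact Hamiltonian. The variable $\omega$ is usually omitted.

This paper has three purposes: \emph{1)} to solve the ergodic problem for
\begin{equation}\label{E}
w_t-\nu\Delta w+H(x,w,w_x)=0,\qquad (x,t)\in\R^n\times(0,+\infty),
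\end{equation}
that is, to show that solutions with affine initial data have a deterministic asymptotic speed; \emph{2)} to find the limit as $\eps\to0$ of the solutions of
\begin{equation}\label{Ee}
w^\eps_t-\eps\nu\Delta w^\eps+H\Big(\frac x\eps,\frac{w^\eps}\eps,w^\eps_x\Big)=0,\qquad w^\eps(\cdot,0)=\varphi;
\end{equation}
\emph{3)} to apply these results to interfaces driven through a disordered medium.

Throughout, there are constants $\Lambda,d_0\geq1$ for which the following conditions hold.
\begin{itemize}
\item[\textbf{(H1)}] Lipschitz Continuity: For all $(x,u,p,\omega)$,
\[
|H(x,u,0)|\leq\Lambda,\qquad |H_u|\leq\Lambda,\qquad |H_x|\leq\Lambda(1+|p|).
\]
\item[\textbf{(H2)}] Growth: Either (a) holds for all $(x,u,p,\omega)$, or (b) does:
\begin{itemize}
\item[(a)] $H\geq\Lambda^{-1}|p|-\Lambda$ and $|H_p|\leq\Lambda$;
\item[(b)] $H\geq\Lambda^{-1}|p|^2-\Lambda$, $|H_p|\leq\Lambda(1+|p|)$ and $p\cdot H_p-H\geq\Lambda^{-1}|p|^2-\Lambda$.
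\end{itemize}
\item[\textbf{(H3)}] Stationarity and Finite Range: The law of $H$ is invariant under translations of $(x,u)$ by $\Z^{n+1}$. The restrictions of $H$ to $U\times\R^n$ and $U'\times\R^n$ are independent whenever $U,U'\subset\R^{n+1}$ are at distance at least $d_0$.
\end{itemize}
Condition (H2) does not restrict the shape of $H$ on bounded sets of $p$. For instance, (b) allows $H=|p|^2+G(x,u,p)$ for any $G$ that satisfies (H1) and is uniformly Lipschitz in $p$.

Using their implicit variational principle \cite{WWY1}, Wang, Wang and Yan \cite{WWY2} constructed the solution semigroup of a convex contact Hamiltonian on a closed manifold. They solved the ergodic problem by choosing a constant $c$ for which an orbit of the semigroup of $H-c$ stays bounded. The classical role of the ergodic problem is to supply the effective Hamiltonian in homogenization \cite{LPV}. For (\ref{Ee}) this requires more: one must know the rate at which orbits escape when they are not bounded. Our first main result shows that this rate exists.

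Call a function of $t$ \emph{negligible} if it is $O(t^{-m})$ as $t\to+\infty$ for every $m$. Let $w^p$ be the solution of (\ref{E}) with $w^p(x,0)=p\cdot x$.

\begin{theorem}\label{th1}
There is a deterministic locally Lipschitz function $\oH:\R^n\to\R$ such that, for every $p\in\R^n$,
\[
\lim_{t\to+\infty}\frac{w^p(0,t)}t=-\oH(p)\qquad\text{in probability.}
\]
Moreover, the following hold for every $\delta>0$.
\begin{itemize}
\item[(i)] The probability that $w^p(0,t)/t$ is at distance more than $\delta$ from the segment with endpoints $0$ and $-\oH(p)$ is negligible.
\item[(ii)] Call $p$ \emph{regular} if $\oH(p)=0$, or if the connected component of $\{\oH\neq0\}$ containing $p$ contains some $p_0$ with $\inf_{x,u,\omega}H(x,u,p_0)>0$ or $\sup_{x,u,\omega}H(x,u,p_0)<0$. If $p$ is regular, then $\PP(|w^p(0,t)/t+\oH(p)|>\delta)$ is negligible.
\end{itemize}
\end{theorem}

Our second main result is the homogenization theorem.

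\begin{theorem}\label{th2}
Let $\varphi$ be Lipschitz on $\R^n$, and let $\overline w$ be the Lipschitz viscosity solution of
\begin{equation}\label{Eb}
\overline w_t+\oH(\overline w_x)=0,\qquad \overline w(\cdot,0)=\varphi.
\end{equation}
Then, on each compact subset of $\R^n\times[0,+\infty)$, $\sup|w^\eps-\overline w|\to0$ in probability as $\eps\to0$. If every $p$ is regular, the convergence is almost sure.
\end{theorem}

A basic example is the quenched Kardar-Parisi-Zhang equation
\begin{equation}\label{KPZ}
h_t=\Delta h+\frac\lambda2|h_x|^2+f(x,h)+F,\qquad h(\cdot,0)=0,
\end{equation}
a standard model for the depinning of interfaces; see \cite{TKD}.

\begin{corollary}\label{cor}
Let $\lambda\neq0$. Let $f$ be a random $C^1$ function on $\R^{n+1}$ satisfying (H3), with $|f|+|\nabla f|$ bounded by a deterministic constant. There is a deterministic nondecreasing function $V$ such that $h(0,t)/t\to V(F)$ in probability for every $F\in\R$. If $V(F)=0$, then $\PP(|h(0,t)|>\delta t)$ is negligible for every $\delta>0$.
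\end{corollary}

For Hamiltonians periodic in $(x,u)$, first-order homogenization is due to Imbert and Monneau \cite{IM}; see also Barles \cite{Ba}. Mitake, Ni and Tran \cite{MNT} obtained rates in the convex periodic case, and Jin \cite{Jin} studied viscous equations with $u/\eps$-dependence. A deterministic periodic Hamiltonian satisfies (H3), so Theorem \ref{th2} extends the periodic theory to random media.

For convex Hamiltonians independent of $u$, stochastic homogenization was proved in \cite{So,RT} for $\nu=0$ and in \cite{KRV,LS} for $\nu>0$. Without convexity it can fail in ergodic media \cite{Zi,FS,FFZ}. Under finite range of dependence it was proved for positively homogeneous Hamiltonians by Armstrong and Cardaliaguet \cite{AC}, for star-shaped sublevel sets by Feldman and Souganidis \cite{FS}, and for oriented differential games by Davini, Saona and Ziliotto \cite{DSZ}. In these three works a structural hypothesis keeps the dynamics moving into unexplored parts of the medium. For interfaces among random obstacles, criteria for pinning or for positive speed are given in \cite{DDS,DS,BT}, and Fischer and Ingmanns \cite{FI} prove quantitative homogenization of forced geometric motions. We are not aware of an earlier theorem that gives the speed for (\ref{E}), with nonconvex $H$ or with $\nu>0$, without a hypothesis separating the pinned and moving regimes.

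There are three difficulties. No subadditive ergodic theorem is available. The semigroup does not commute with the addition of constants, so a local change of the medium may be amplified exponentially. Finally, the graph may stay near one point for an arbitrarily long time.

We therefore do not begin with a concentration estimate. Let $c_-(p)$ be the largest speed that is guaranteed outside events of negligible probability, and suppose $c_-(p)\neq0$. A plane moving at this speed meets independent parts of the medium. If a higher speed occurred with non-vanishing probability, every characteristic of $w_t=c_-(w_x)$ would benefit from it, and a slightly higher speed would hold with probability close to one. A renormalization argument then contradicts the definition of $c_-$. The same reasoning applies to the corresponding upper bound $c_+$. In the only remaining case both bounds vanish, and there is nothing to prove.

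Several ingredients are borrowed. The use of independent occasional gains to improve a speed is in the spirit of the Hammersley-Kesten treatment of superconvolutive sequences \cite{Ha}. The renormalization is of a kind familiar from percolation; compare \cite{BT}. The passage to the limit follows Barles and Souganidis \cite{BS}.

We do not know whether the convergence in Theorem \ref{th2} is always almost sure. Note also that (H3) requires decorrelation in $u$, so it does not cover random Hamiltonians independent of $u$.

Section 2 collects the properties of the semigroup that we use. Section 3 studies the extremal speeds and contains the main argument. Theorem \ref{th1} and Corollary \ref{cor} are proved in Section 4, and Theorem \ref{th2} in Section 5. Two deterministic lemmas are proved in the Appendix.

\medskip
\textbf{Notations}.
\begin{itemize}
\item $B_r(\cdot)$ is a closed ball in $\R^n$ or $\R^{n+1}$, and $B_r=B_r(0)$.
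\item For $z=(y,v)\in\R^n\times\R$ and $p\in\R^n$, $P_{z,p}(x)=v+p\cdot(x-y)$.
\item $\langle x\rangle=(1+|x|^2)^{1/2}$, $s_+=\max\{s,0\}$, and $[s]$ is the integer part of $s$.
\item All constants may depend on $n$, $\nu$, $\Lambda$ and $d_0$.
\end{itemize}

\section{Preliminaries and definitions}

\noindent\emph{Solution semigroup}.

We use the following standard facts; see \cite{CIL}. For Lipschitz $\varphi$, equation (\ref{E}) has a unique continuous viscosity solution $w(x,t)=T_t\varphi(x)$ with initial value $\varphi$ that is Lipschitz in $x$, uniformly on bounded time intervals. Indeed, doubling the variables and using only (H1) bounds the Lipschitz constant by $(1+\mathrm{Lip}\,\varphi)e^{2\Lambda t}$, so on a bounded time interval one may truncate $H$ for large $|p|$.

The comparison principle holds in this class, and $\{T_t\}_{t\geq0}$ is an order-preserving semigroup. The solution depends continuously on $\nu$, on $H$ and on equi-Lipschitz data, for locally uniform convergence. In particular it is measurable in $\omega$. If $\nu>0$, it is classical for $t>0$. The solution of (\ref{Ee}) is
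\[
w^\eps(x,t)=\eps\,T_{t/\eps}\big[\eps^{-1}\varphi(\eps\,\cdot)\big](x/\eps).
\]
If $\varphi$ is $L$-Lipschitz, comparison with a mollification of $\varphi$ at unit scale gives
\begin{equation}\label{bound}
|T_t\varphi-\varphi|\leq C_L(t+1).
\end{equation}

\noindent\emph{Locality and spreading}.

The Lipschitz bound above is useless at large times. The next two lemmas replace it. They hold for every Hamiltonian satisfying (H1)-(H2), and are proved in the Appendix.

\begin{lemma}[Locality]\label{loc}
For each $L$ there is $M=M(L)$ such that the following hold for $r\geq1$, $0\leq t\leq2r$, $y\in\R^n$ and $L$-Lipschitz $\varphi$, $\psi$.
\begin{itemize}
\item[(i)] If $\varphi\leq\psi$ on $B_{Mr}(y)$, then $T_t\varphi(y)\leq T_t\psi(y)+1$.
\item[(ii)] If two Hamiltonians agree on $B_{Mr}((y,\varphi(y)))\times\R^n$, the corresponding values of $T_t\varphi(y)$ differ by at most $1$.
\end{itemize}
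\end{lemma}

\begin{lemma}[Spreading]\label{spread}
For each $L$ there are $\alpha\in(0,1]$ and $C$ with the following property. For $\delta\in(0,1/6]$, $r\geq r_0(L,\delta)$ and $L$-Lipschitz $\varphi$,
\[
T_{t+s}\varphi(x')\leq T_t\varphi(x)+C\delta r
\]
whenever $t\in[r/2,r]$, $s\in[\delta r,3\delta r]$ and $|x'-x|\leq\alpha\delta r$.
\end{lemma}

\noindent\emph{Empirical speeds}.

For $z=(y,v)$ and $r\geq1$, define
\[
X_r(z,p)=\frac{T_rP_{z,p}(y)-v}{r}.
\]
Comparison with moving planes gives
\begin{equation}\label{Xb}
-\sup_{x,u,\omega}H(x,u,p)\leq X_r(z,p)\leq-\inf_{x,u,\omega}H(x,u,p).
\end{equation}
A deviation of $X_r$ in either direction is visible on a region of size comparable to $r$.

\begin{corollary}[Persistence]\label{pers}
Given $p$, $a\in\R$, $g>0$ and a sign $\pm$, there are $\tau\in[2/3,4/3]$ and $\theta_0\in(0,1/6]$ such that, for all large $r$ and all $z=(y,v)$, the inequality $\pm(X_r(z,p)-a)\geq g$ implies
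\[
\pm\big(T_tP_{z,p}(x)-P_{z,p}(x)-at\big)\geq\frac{gr}2\qquad\text{for }|x-y|\leq\theta_0r,\quad|t-\tau r|\leq\theta_0r.
\]
\end{corollary}

\begin{proof}
Take $\alpha$, $C$ from Lemma \ref{spread} with $L=|p|$. Choose $\delta\leq1/6$ with $(C+|p|+3|a|)\delta\leq g/2$, and put $\tau=1\mp2\delta$, $\theta_0=\alpha\delta$. For $(x,t)$ as stated, the lemma gives $T_rP_{z,p}(y)\leq T_tP_{z,p}(x)+C\delta r$ for the sign $+$, and $T_tP_{z,p}(x)\leq T_rP_{z,p}(y)+C\delta r$ for the sign $-$. Both claims follow.
\end{proof}

\noindent\emph{Decoupling}.

When a slope $p$ is fixed, we write $L=1+|p|$, $M=M(L)$ and $M'=M+L+1$. A bounded measurable function of $H$ is \emph{local at $(k,r)$} if it changes by at most $1/r$ when $H$ is changed outside $B_{M'r}(k)\times\R^n$. By Lemma \ref{loc}, $\min_{B_r(k)}X_r(\cdot,p)$ is local at $(k,r)$.

\begin{lemma}\label{dec}
Let $r\geq d_0$, and let $k_1,\dots,k_I$ be at mutual distances at least $(2M'+1)r$. If $Y_i$ is local at $(k_i,r)$, then for all $s\in\R$,
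\[
\PP\big(Y_i<s-2/r\text{ for all }i\big)\leq\prod_{i=1}^I\PP(Y_i<s).
\]
\end{lemma}

\begin{proof}
Let $Y_i'$ be the conditional expectation of $Y_i$ given the restriction of $H$ to $B_{M'r}(k_i)\times\R^n$. Using a regular conditional distribution, we get $|Y_i-Y_i'|\leq1/r$ almost surely. The $Y_i'$ are independent by (H3). Hence the left side is at most $\prod_i\PP(Y_i'<s-1/r)\leq\prod_i\PP(Y_i<s)$.
\end{proof}

\section{Extremal speeds}

This section uses only (H3), the fact that $T_t$ is an order-preserving semigroup, (\ref{bound}), (\ref{Xb}), Lemma \ref{loc} and Corollary \ref{pers}. These properties also hold for the reflected semigroup $\varphi\mapsto-T_t(-\varphi)$. Thus each statement about lower bounds has a counterpart for upper bounds, which we refer to as its \emph{reflection}.

\subsection{Definition and continuity}

Put $\uX_r(p)=\min_{B_r}X_r(\cdot,p)$ and $\oX_r(p)=\max_{B_r}X_r(\cdot,p)$. For large $r$ and $K\geq1$, the ball $B_{Kr}$ is covered by at most $CK^{n+1}$ balls of radius $r$ with centers in $\Z^{n+1}$. By stationarity,
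\begin{equation}\label{cover}
\PP\Big(\min_{B_{Kr}}X_r(\cdot,p)<c\Big)\leq CK^{n+1}\,\PP\big(\uX_r(p)<c\big).
\end{equation}

\begin{definition}[Extremal speeds]
With $r\to+\infty$, let
\begin{align*}
c_-(p)&=\sup\{c:\PP(\uX_r(p)<c)\text{ is negligible}\},&
c_*(p)&=\sup\{c:\PP(\uX_r(p)<c)\to0\},\\
c_+(p)&=\inf\{c:\PP(\oX_r(p)>c)\text{ is negligible}\},&
c^*(p)&=\inf\{c:\PP(\oX_r(p)>c)\to0\}.
\end{align*}
\end{definition}

These numbers are finite by (\ref{Xb}), and $c_-\leq c_*\leq c^*\leq c_+$.

\begin{lemma}\label{lip}
The functions $c_-$, $c_*$, $c^*$, $c_+$ are locally Lipschitz.
\end{lemma}

\begin{proof}
Let $|p|,|p'|\leq L$ and $M=M(L)$. For $z=(y,v)$ put $z'=(y,v-Mr|p-p'|)$. Then $P_{z,p'}\geq P_{z',p}$ on $B_{Mr}(y)$, so Lemma \ref{loc} gives
\[
X_r(z,p')\geq X_r(z',p)-M|p-p'|-1/r.
\]
By (\ref{cover}), $c_-(p')\geq c_-(p)-M|p-p'|$, and likewise for $c_*$. The other two functions are treated by reflection.
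\end{proof}

\subsection{Consistency}

Let $c:\R^n\to\R$ be continuous and fix $\omega$. A sequence $\eps_j\to0$ is \emph{admissible for $c$} if
\[
\liminf_{j\to\infty}\ \min_{|z|\leq K/\eps_j}X_{[h/\eps_j]}(z,p)\geq c(p)
\]
for all $p\in\mathbf{Q}^n$ and all positive rationals $h$, $K$. By (\ref{cover}), the Borel-Cantelli lemma and a diagonal argument, we have two facts.
\begin{itemize}
\item[(A1)] Almost surely, every sequence $\eps_j\to0$ is admissible for $c_-$.
\item[(A2)] Every deterministic sequence $\eps_j\to0$ has a deterministic subsequence that is almost surely admissible for $c_*$.
\end{itemize}

\begin{lemma}\label{cons}
Let $\eps_j$ be admissible for $c$. Let $w_j$ solve (\ref{Ee}) with $\eps=\eps_j$ and with equi-Lipschitz initial data converging locally uniformly. Then
\[
w_*(x,t):=\liminf_{j\to\infty,\ (x',t')\to(x,t)}w_j(x',t')
\]
is a viscosity supersolution of $w_t-c(w_x)=0$ for $t>0$.
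\end{lemma}

\begin{proof}
By (\ref{bound}), $|w_j(x,t)|\leq C(1+|x|+t)$. Let $\phi$ be smooth and let $w_*-\phi$ have a strict minimum, equal to $0$, at $(x_0,t_0)$ on $Q=B_\rho(x_0)\times[t_0-\rho,t_0+\rho]$, where $0<\rho<t_0$. Along a subsequence, $w_j-\phi$ attains its minimum $\mu_j\to0$ over $Q$ at points $(x_j,t_j)\to(x_0,t_0)$.

Let $h>0$ be a small rational and $h_j=\eps_j[h/\eps_j]$. Let $\Pi$ be the nearest-point projection onto $B_{\rho/2}(x_0)$. For $L_1$ large, independent of $j$ and $h$, the function
\[
\psi_j(x)=\phi(\Pi x,t_j-h_j)+\mu_j-L_1|x-\Pi x|
\]
lies below $w_j(\cdot,t_j-h_j)$ on $\R^n$. It is $L$-Lipschitz for some $L\geq1+|\phi_x(x_0,t_0)|$ independent of $j$ and $h$. Let $M=M(L)$ and take $h<\min\{1,\rho/(4M)\}$. Choose a rational $p$ within $h$ of $\phi_x(x_0,t_0)$. By Taylor's formula, for large $j$,
\[
\psi_j(x)\geq v_j+p\cdot(x-x_j)\ \text{ on }B_{Mh_j}(x_j),\qquad v_j:=w_j(x_j,t_j)-\phi_t(x_0,t_0)h_j-Ch^2,
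\]
where $C$ is independent of $h$. Monotonicity and Lemma \ref{loc}, rescaled, give
\[
w_j(x_j,t_j)\geq v_j+h_jX_{[h/\eps_j]}\big((x_j,v_j)/\eps_j,\,p\big)-\eps_j.
\]
Letting $j\to\infty$ yields $\phi_t(x_0,t_0)\geq c(p)-Ch$. Now let $h\to0$.
\end{proof}

\subsection{Finite-size criterion}

In the next proposition it is essential that $\eta$ does not depend on $\gamma$.

\begin{proposition}\label{fsc}
Suppose $a:=c_-(p)\neq0$. There is $\eta>0$ such that
\[
\liminf_{r\to+\infty}\PP\big(\uX_r(p)<a+\gamma\big)\geq\eta\qquad\text{for every }\gamma>0.
\]
\end{proposition}

\begin{proof}
We omit $p$ from the notation and may assume $\gamma\leq|a|/4$. By the definition of $a$, the function $f(r):=\PP(\uX_r<a-\gamma)$ is negligible. The constants $K$, $K_1$, $K_2$, $K_3$ below depend on $p$ and $a$, but not on $\gamma$.

\medskip
\noindent\textbf{Step 1}. We show that there is $K\geq1$ such that, for all large $r$, all integers $N\geq1$ and all $c\in[a,a+\gamma]$,
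\begin{equation}\label{ren}
\PP\Big(\uX_{Nr}<c-\frac{K\gamma}N-\frac3r\Big)\leq KN^{2n+2}\Big(\PP(\uX_r<c)^2+f(r)\Big).
\end{equation}
Put $K_1=M+2C_L+2|a|$ and $K_2=1+LK_1+2|a|$. Cover $B_{K_2Nr}$ by at most $CN^{n+1}$ balls $B_r(k)$ with $k\in\Z^{n+1}$. Call $k$ bad if $\min_{B_r(k)}X_r<c-2/r$. By Lemma \ref{dec} and a union bound, outside an event whose probability is bounded as in (\ref{ren}), any two bad points are within distance $(2M'+1)r$, and $X_r\geq a-\gamma$ on all the balls. In that case there is a ball $\mathcal B$ of radius $(2M'+2)r$ such that
\begin{equation}\label{good}
X_r\geq a-\gamma\ \text{ on }B_{K_2Nr},\qquad X_r\geq c-2/r\ \text{ on }B_{K_2Nr}\setminus\mathcal B.
\end{equation}

Assume (\ref{good}) and fix $z=(y,v)\in B_{Nr}$. Define $v_0=v$, $P_i=P_{(y,v_i),p}$ and
\[
v_{i+1}=v_i+s_ir-1,\qquad
s_i=\begin{cases}a-\gamma,&\text{if the graph of $P_i$ meets }\mathcal B,\\ c-2/r,&\text{otherwise.}\end{cases}
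\]
For large $r$, every increment $v_{i+1}-v_i$ has the sign of $a$ and modulus between $|a|r/2$ and $2|a|r$. The heights $v'$ for which the graph of $P_{(y,v'),p}$ meets $\mathcal B$ form an interval of length at most $2L(2M'+2)r$. Hence the first case occurs at most $K_3:=1+4L(2M'+2)/|a|$ times. Since $a-\gamma\geq c-2\gamma$,
\begin{equation}\label{vN}
v_N-v\geq Nrc-2K_3\gamma r-3N.
\end{equation}

Let $\rho_i=(N-i)K_1r$ and $\phi_i(x)=P_i(x)-(|x-y|-\rho_i)_+$, an $L$-Lipschitz function. We claim that $T_r\phi_i\geq\phi_{i+1}$ for $0\leq i<N$.

If $|x-y|\leq\rho_i-Mr$, then $\phi_i=P_i$ on $B_{Mr}(x)$ and $(x,P_i(x))\in B_{K_2Nr}$. Lemma \ref{loc} and (\ref{good}) give
\[
T_r\phi_i(x)\geq P_i(x)+rX_r\big((x,P_i(x))\big)-1\geq P_{i+1}(x)\geq\phi_{i+1}(x).
\]
If $|x-y|>\rho_i-Mr$, then (\ref{bound}) gives
\begin{align*}
T_r\phi_i(x)&\geq P_{i+1}(x)-2|a|r-2C_Lr-(|x-y|-\rho_i+Mr)\\
&=P_{i+1}(x)-(|x-y|-\rho_{i+1})\geq\phi_{i+1}(x).
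\end{align*}
This proves the claim. Since $P_0\geq\phi_0$, we obtain $T_{Nr}P_0(y)\geq\phi_N(y)=v_N$. Together with (\ref{vN}), this proves (\ref{ren}).

\medskip
\noindent\textbf{Step 2}. Fix an integer $N_0\geq8K$ and put
\[
N_j=2^jN_0,\qquad A_j=KN_j^{2n+2},\qquad\eta=\frac1{2A_1}.
\]
Suppose the proposition fails for this $\eta$ and some $\gamma$. Then there are arbitrarily large $r_0$ with $\PP(\uX_{r_0}<a+\gamma)<\eta$. Define
\[
r_{j+1}=N_jr_j,\qquad a_0=a+\gamma,\qquad a_{j+1}=a_j-\frac{K\gamma}{N_j}-\frac3{r_j},\qquad q_j=\PP(\uX_{r_j}<a_j).
\]
For large $r_0$ we have $a_j\geq a+\gamma/2$ for all $j$. Put $Q_j=A_{j+1}q_j$ and $F_j=A_{j+1}^2f(r_j)$. Since $A_jA_{j+2}=A_{j+1}^2$, (\ref{ren}) gives
\[
Q_{j+1}\leq Q_j^2+F_j,\qquad Q_0\leq1/2.
\]
As $N_j\leq N_0r_j$ and $f$ is negligible, $F_jr_{j+1}^m\to0$ for every $m$, and $\sup_jF_j\leq1/4$ if $r_0$ is large. Hence $Q_j\leq1/2$ for all $j$, and $Q_j\to0$. For any $m$,
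\begin{align*}
Q_{j+1}N_{j+1}^m&\leq(2^mQ_j)\,Q_jN_j^m+F_jN_{j+1}^m,\\
Q_{j+1}r_{j+1}^m&\leq(Q_jN_j^m)\,Q_jr_j^m+F_jr_{j+1}^m.
\end{align*}
The first inequality shows that $Q_jN_j^m\to0$. The second then shows that $Q_jr_j^m\to0$.

\medskip
\noindent\textbf{Step 3}. Let $R\in[r_{j+1},r_{j+2}]$ and $N=[R/r_j]$, so that $N_j\leq N\leq R\leq Cr_j^3$. For $z\in B_R$ put $z'=z-(0,2C_Lr_j)$. By (\ref{bound}), $T_{R-Nr_j}P_{z,p}\geq P_{z',p}$. Therefore
\[
X_R(z)\geq X_{Nr_j}(z')-C/N,
\]
and $z'\in B_{2Nr_j}$ for large $j$. Apply (\ref{cover}), and (\ref{ren}) with $r=r_j$ and $c=a_j$. For large $j$ this gives
\[
\PP(\uX_R<a+\gamma/4)\leq CN^{2n+2}\big(q_j^2+f(r_j)\big).
\]
By Step 2 the right side is negligible in $R$. Thus $c_-(p)\geq a+\gamma/4$, a contradiction.
\end{proof}

\subsection{Improvement of the speed}

\begin{proposition}\label{imp}
Suppose that $c_-$ is differentiable at $p$, that $a:=c_-(p)\neq0$, and that $c^*(p)>a$. Then for every $\eta>0$ there is $\gamma>0$ such that
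\[
\liminf_{r\to+\infty}\PP\big(\uX_r(p)<a+\gamma\big)\leq\eta.
\]
\end{proposition}

\begin{proof}
Since $c^*(p)>a$, there are $g>0$, $\pi_0>0$ and $r_j\to+\infty$ with $\PP(\oX_{r_j}(p)>a+g)\geq\pi_0$.

\medskip
\noindent\textbf{Step 1}. We first produce a gain at a prescribed place. Take $\tau$ and $\theta_0$ from Corollary \ref{pers} with the sign $+$, and let $\theta=\min\{\theta_0/3,\,g/(16L)\}$. For $k\in\Z^{n+1}$ define
\[
Z_r(k)=\min\ \frac1r\big(T_tP_{z,p}(x)-P_{z,p}(x)-at\big),
\]
where the minimum is over $z=(y,v)\in B_{\theta r}(k)$, $x\in B_{\theta r}(y)$ and $|t-\tau r|\leq\theta r$. This variable is local at $(k,r)$, and its law does not depend on $k$.

Suppose $r$ is large and $X_r(z_0,p)>a+g$ for some $z_0=(y_0,v_0)\in B_r$. Put $z_1=z_0+(0,2L\theta r)$, and let $k$ be a lattice point with $z_1\in B_{\theta r}(k)$. For $z$ and $x$ as in the definition of $Z_r(k)$, we have $|z-z_1|\leq2\theta r$. Consequently
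\[
0\leq P_{z,p}-P_{z_0,p}\leq4L\theta r\leq gr/4,\qquad|x-y_0|\leq\theta_0r.
\]
Monotonicity and Corollary \ref{pers} give $Z_r(k)\geq g/4$. The point $z_1$ lies in $B_{(1+g)r}$, which is covered by a number of balls $B_{\theta r}(k)$ bounded independently of $r$. Hence there is $\pi_1>0$ such that, for large $j$,
\begin{equation}\label{gain}
\PP\big(Z_{r_j}(k)\geq g/4\big)\geq\pi_1\qquad\text{for all }k\in\Z^{n+1}.
\end{equation}

\medskip
\noindent\textbf{Step 2}. Next we place a gain on every characteristic. Let $b=\nabla c_-(p)$ and
\[
\xi=(-b,\ a-p\cdot b)\in\R^{n+1}.
\]
This is the velocity in $(x,u)$ of a characteristic of $w_t=c_-(w_x)$ along the moving plane. Since $a\neq0$, we have $\xi\neq0$.

Let $D=(2M'+2)/|\xi|$. For a large number $S$, put $I=[(S-2)/D]$ and $t_i=iD$ for $1\leq i\leq I$. Let $\mathcal N$ be a $\theta/4$-net of $B_S\subset\R^{n+1}$ with at most $CS^{n+1}$ points. For $\zeta\in\mathcal N$, let $k_j(\zeta,i)$ be a lattice point nearest to
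\[
r_j\big(\zeta+(S-\tau)(b,\,p\cdot b)+t_i\xi\big).
\]
Let $G_j$ be the event that for each $\zeta\in\mathcal N$ there is $i\leq I$ with
\begin{equation}\label{G}
Z_{r_j}\big(k_j(\zeta,i)\big)\geq g/4-2/r_j.
\end{equation}
For fixed $\zeta$ and large $j$, the points $k_j(\zeta,i)$ are at mutual distances at least $(2M'+1)r_j$. By Lemma \ref{dec} and (\ref{gain}), $\PP(G_j^c)\leq CS^{n+1}(1-\pi_1)^I$. Fix $S$ so large that this bound is at most $\eta$.

Choose a smooth $\chi:\R^n\to[0,1]$ supported in $B_{\theta/2}$ with $\chi(0)=1$. By differentiability, there is $\sigma\in(0,g/8]$ such that
\begin{equation}\label{diff}
c_-(p+\sigma\nabla\chi)\geq a+\sigma b\cdot\nabla\chi-\frac\sigma{2S}\qquad\text{on }\R^n.
\end{equation}
Set $\gamma=\sigma/(4S)$.

\medskip
\noindent\textbf{Step 3}. We claim that, almost surely, only finitely many of the events
\[
G_j\cap\{\uX_{Sr_j}(p)<a+\gamma\}
\]
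occur. Their probabilities then tend to $0$, and the proposition follows.

Fix $\omega$ as in (A1) and suppose that infinitely many occur. Along a subsequence, there are $z_j=(y_j,v_j)\in B_S$ converging to some $z=(y,v)$ such that the solutions $w_j$ of (\ref{Ee}), with $\eps=1/r_j$ and initial data $P_{z_j,p}$, satisfy
\[
w_j(y_j,S)<v_j+(a+\gamma)S.
\]
Choose $\zeta\in\mathcal N$ with $|\zeta-z|\leq\theta/4$. Passing to a further subsequence, we may assume that (\ref{G}) holds for one index $i$ and all $j$. Let $P=P_{z,p}$, and let $w_*$ be the lower limit of Lemma \ref{cons}. Then
\begin{equation}\label{up}
w_*(y,S)\leq v+(a+\gamma)S.
\end{equation}
The function $w_*$ is a supersolution of $w_t-c_-(w_x)=0$, and $|w_*-P|\leq Ct$ by (\ref{bound}). Comparison with the classical solution $P+at$ gives
\begin{equation}\label{low}
w_*(x,t)\geq P(x)+at.
\end{equation}

Put $x(t)=y+(S-t)b$, $t_*=t_i+\tau<S$ and $y'=x(t_*)$. Then
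\[
\big(y',P(y')+at_i\big)=z+(S-\tau)(b,\,p\cdot b)+t_i\xi.
\]
Thus $z':=(y',P(y')+at_i-\theta/4)$ satisfies $r_jz'\in B_{\theta r_j}(k_j(\zeta,i))$ for large $j$. Using (\ref{low}) on a large ball and (\ref{bound}) outside it, we get for large $j$
\[
w_j(x,t_i)\geq P_{z',p}(x)-(|x-y'|-M-1)_+\qquad\text{for all }x\in\R^n.
\]
Monotonicity, Lemma \ref{loc} and (\ref{G}) now give
\[
w_j(x,t)\geq P(x)+at+\frac g4-\frac\theta4-\frac3{r_j}\qquad\text{for }|x-y'|\leq\theta,\quad|t-t_*|\leq\theta.
\]
Hence $w_*(\cdot,t_*)\geq P+at_*+g/8$ on $B_{\theta/2}(y')$.

For $t\geq t_*$, consider
\[
\phi(x,t)=P(x)+at+\sigma\chi\big(x-x(t)\big)-\frac{\sigma(t-t_*)}{2S}.
\]
The preceding bound and (\ref{low}) show that $\phi\leq w_*$ at $t=t_*$. By (\ref{diff}), $\phi_t\leq c_-(\phi_x)$. Since $\phi_x$ is bounded and $\phi-w_*$ is bounded on bounded time intervals, comparison gives $\phi\leq w_*$ for $t\geq t_*$. In particular,
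\[
w_*(y,S)\geq v+aS+\sigma/2=v+(a+2\gamma)S,
\]
which contradicts (\ref{up}).
\end{proof}

\section{Application I: Ergodic problem for $w_t-\nu\Delta w+H(x,w,w_x)=0$}

\begin{proposition}\label{main}
We have $c_*=c^*$ on $\R^n$. Denoting this function by $\bar c$, both $c_-(p)$ and $c_+(p)$ belong to $\{0,\bar c(p)\}$ for every $p$.
\end{proposition}

\begin{proof}
Suppose that $c_-$ is differentiable at $p$ and $c_-(p)\neq0$. If $c^*(p)>c_-(p)$, take $\eta$ from Proposition \ref{fsc} and apply Proposition \ref{imp} with $\eta/2$. This gives a contradiction, so $c^*(p)=c_-(p)$.

By Lemma \ref{lip} and Rademacher's theorem, such points are dense in the open set $\{c_-\neq0\}$. By continuity, $c_-=c_*=c^*$ on this set. By reflection, $c_*=c^*=c_+$ on $\{c_+\neq0\}$. At any remaining point $c_-=c_+=0$, and hence $c_*=c^*=0$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{th1}}.
Let $\oH=-\bar c$, which is locally Lipschitz by Lemma \ref{lip}. Since
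\[
\uX_t(p)\leq \frac{w^p(0,t)}t\leq\oX_t(p),
\]
the convergence in probability follows from $c_*=c^*=\bar c$. By Proposition \ref{main}, $[c_-(p),c_+(p)]$ is contained in the segment with endpoints $0$ and $\bar c(p)$. This gives (i).

For (ii) it suffices to prove that
\begin{equation}\label{reg}
c_-(p)=c_+(p)=\bar c(p)\qquad\text{for every regular }p.
\end{equation}
If $\bar c(p)=0$, this is part of Proposition \ref{main}. Otherwise, let $W$ be the component of $\{\bar c\neq0\}$ containing $p$. On $W$ the functions $c_\pm/\bar c$ are continuous with values in $\{0,1\}$, so they are constant. By (\ref{Xb}), neither vanishes at the point $p_0$ in the definition of regularity. This proves (\ref{reg}).\hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary \ref{cor}}.
If $\lambda<0$, then $h$ solves (\ref{E}) with $\nu=1$ and $H=\frac{|\lambda|}2|p|^2-f(x,u)-F$. If $\lambda>0$, then $-h$ solves (\ref{E}) with $\nu=1$ and $H=\frac\lambda2|p|^2+f(x,-u)+F$. Both Hamiltonians satisfy (H1), (H2)(b) and (H3), so Theorem \ref{th1} applies with $p=0$. The monotonicity of $V$ follows from the comparison principle.\hfill$\Box$

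\section{Application II: Homogenization}

\noindent\emph{Proof of Theorem \ref{th2}}.
Since $\oH$ is continuous and independent of $x$, problem (\ref{Eb}) has a Lipschitz solution $\overline w$. Moreover, $\overline w$ lies above every upper semicontinuous subsolution, and below every lower semicontinuous supersolution, that stays within $Ct$ of $\varphi$; see \cite[Section 2]{DK}.

Let $\eps_j\to0$ be deterministic. By (A2) and Proposition \ref{main}, a subsequence is almost surely admissible for $\bar c$ and also satisfies the reflected condition. Fix such an $\omega$, and let $w_*$ and $w^*$ be the lower and upper half-relaxed limits of $w^{\eps_j}$ along this subsequence. By (\ref{bound}),
\[
\varphi-Ct\leq w_*\leq w^*\leq\varphi+Ct.
\]
By Lemma \ref{cons} and its reflection, $w_*$ is a supersolution and $w^*$ is a subsolution of (\ref{Eb}). Hence $w^*\leq\overline w\leq w_*$, and the subsequence converges to $\overline w$ locally uniformly. Every sequence therefore has an almost surely convergent subsequence with limit $\overline w$, which proves convergence in probability.

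If every $p$ is regular, then $c_-=c_+=\bar c$ by (\ref{reg}). By (A1) and its reflection, there is one event of full probability on which the argument above applies to every sequence $\eps_j\to0$. The convergence is then almost sure.\hfill$\Box$

\section{Appendix: Proofs of Lemmas \ref{loc} and \ref{spread}}

Conditions (H1)-(H2) are invariant under all translations of $(x,u)$. We use this to normalize the base point. Constants may depend on $L$.

\medskip
\noindent\emph{Proof of Lemma \ref{loc}}.
Assume $y=0$ and $\varphi(0)=0$. Let $w$ and $\tilde w$ be the solutions for the pairs $(H,\varphi)$ and $(\tilde H,\tilde\varphi)$. Suppose that $\tilde\varphi$ is $L$-Lipschitz, that $\tilde\varphi=\varphi$ on $B_{Mr}$, and that $\tilde H=H$ on $B_{Mr}\times\R^n$. We prove that $|w(0,t)-\tilde w(0,t)|\leq1$ for $t\leq2r$. This contains (ii), and (i) follows by taking $\tilde\varphi=\min\{\varphi,\psi\}\leq\psi$. The constants below are uniform for bounded $\nu$, so by stability we may assume $\nu>0$.

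By (\ref{bound}), $|w|,|\tilde w|\leq L|x|+C_0r$ for $t\leq2r$. Let $K$ be a large constant, chosen below, and put $M=K(1+L)+C_0$. On $Q=B_{Kr}\times[0,2r]$ both functions solve the equation with Hamiltonian $H$, and they have the same initial value.

In case (a), put $\kappa=1$, $W=w$ and $\Phi(x,W,q)=-H(x,W,q)$. In case (b), put $\kappa=1/(2\Lambda(1+\nu))$, $W=e^{-\kappa w}$ and
\[
\Phi(x,W,q)=\kappa W\big(H(x,u,p)-\nu\kappa|p|^2\big),\qquad u=-\frac{\log W}\kappa,\quad p=-\frac q{\kappa W}.
\]
Define $\tilde W$ from $\tilde w$ in the same way. In both cases $W$ and $\tilde W$ solve $W_t-\nu\Delta W=\Phi(x,W,W_x)$ in $Q$. In case (b),
\[
\Phi_q=-H_p+2\nu\kappa p,\qquad
\Phi_W=-H_u-\kappa\big(p\cdot H_p-H-\nu\kappa|p|^2\big)\leq2\Lambda-\frac{\kappa|p|^2}{2\Lambda}.
\]
Thus, with $\sigma=\kappa L+1$, in both cases $\Phi_W+\sigma|\Phi_q|\leq C_1$.

Integrating along segments, we see that $d=W-\tilde W$ solves
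\[
d_t-\nu\Delta d=\beta_0d+\beta\cdot d_x
\]
with bounded coefficients satisfying $\beta_0+\sigma|\beta|\leq C_1$. Also $d=0$ at $t=0$, and $|d|\leq2e^{\kappa(LK+C_0)r}$ for $|x|=Kr$. For $C_2=C_1+\nu(\sigma^2+n\sigma)$, the function
\[
2\exp\big(\sigma\langle x\rangle+C_2t+\kappa C_0r-Kr\big)
\]
is a supersolution of this linear equation and dominates $|d|$ on the parabolic boundary of $Q$. Hence $|d(0,t)|\leq e^{(C-K)r}$, with $C$ independent of $K$. In case (b) we also have $W(0,t),\tilde W(0,t)\geq e^{-\kappa C_0r}$. So in both cases $|w(0,t)-\tilde w(0,t)|\leq e^{(C'-K)r}$, and we take $K\geq C'$.\hfill$\Box$

\medskip
\noindent\emph{Proof of Lemma \ref{spread}}.
Let $w(\cdot,t)=T_t\varphi$, and assume $x=0$ and $\varphi(0)=0$. Take $\alpha=1/(8\Lambda)$.

If $\nu=0$, then $w$ is a Lipschitz subsolution of $w_t+\Lambda^{-1}|w_x|=\Lambda+1$ on bounded time intervals. It therefore increases at rate at most $\Lambda+1$ along lines of speed at most $1/\Lambda$, which gives the lemma.

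Assume now $\nu>0$, and let $r$ be large in terms of $L$ and $\delta$. We have $|w(y,t')|\leq L|y|+Cr$ for $t'\leq2r$. Hence
\[
w(y,t')+r^{1/3}(|y|+t-t')
\]
attains its minimum over $\R^n\times[0,t]$ at a point $(x_1,t_1)$ with $|x_1|+t-t_1\leq Cr^{2/3}$. Put $\mu=w(x_1,t_1)$. Then $\mu\leq w(0,t)$ and
\begin{equation}\label{ek}
w(y,t')\geq\mu-r^{1/3}\big(|y-x_1|+t_1-t'\big)\qquad\text{for }0\leq t'\leq t_1.
\end{equation}
We start from time $t_1-1$. The remaining time $s_1=t+s-(t_1-1)$ lies in $[\delta r,4\delta r]$. It suffices to show that $w(x',t_1-1+s_1)\leq\mu+C\delta r$.

\medskip
\noindent\textbf{Case (a)}. Let $\kappa=1/(4\Lambda\nu)$, and choose $\rho\geq1$ with $e^{-\kappa\rho}\leq\delta$. The function $w$ solves $w_t-\nu\Delta w+\beta\cdot w_x=f$ with $|\beta|,|f|\leq\Lambda$. The parabolic Harnack inequality \cite{AS} states that a nonnegative solution $v$ of such an equation on $B_{2\rho}(x_1)\times[t_1-2,t_1]$ satisfies
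\[
\max_{B_\rho(x_1)}v(\cdot,t_1-1)\leq C_\rho\big(v(x_1,t_1)+1\big).
\]
By (\ref{ek}) it applies to $v=w-\mu+(2\rho+2)r^{1/3}$. Thus
\begin{equation}\label{init}
w(\cdot,t_1-1)\leq\mu+C_\rho'r^{1/3}\ \text{ on }B_\rho(x_1),\qquad w(y,t_1-1)\leq\mu+L|y-x_1|+C_0r\ \text{ on }\R^n,
\end{equation}
where the second bound comes from (\ref{bound}).

Put $E(y,s')=\exp\big(\kappa(\langle y-x_1\rangle-\rho-2\alpha s')\big)$. Then
\[
E_{s'}-\nu\Delta E+\Lambda^{-1}|E_y|\geq\kappa E\Big(\frac{|y-x_1|}{\Lambda\langle y-x_1\rangle}-\frac1{2\Lambda}-\frac{n\nu}{\langle y-x_1\rangle}\Big).
\]
The bracket is bounded, and it is nonnegative outside a ball centered at $x_1$ whose radius depends only on $n$, $\nu$ and $\Lambda$. So the right side is at least $-2\alpha\kappa C_1e^{-\kappa(\rho+2\alpha s')}$, with $C_1$ independent of $\rho$. It follows that
\[
\Psi=\mu+C_\rho'r^{1/3}+\Lambda s'+(C_0+1)r\Big(E+C_1e^{-\kappa\rho}\big(1-e^{-2\alpha\kappa s'}\big)\Big)
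\]
is a supersolution of $\Psi_{s'}-\nu\Delta\Psi+\Lambda^{-1}|\Psi_y|=\Lambda$. By (H2)(a), $w(\cdot,t_1-1+s')$ is a subsolution.

For large $r$, (\ref{init}) gives $w(\cdot,t_1-1)\leq\Psi(\cdot,0)$. Since $\Psi$ grows faster than $w$ at infinity, the maximum principle yields $w(\cdot,t_1-1+s_1)\leq\Psi(\cdot,s_1)$. Finally $\langle x'-x_1\rangle\leq2\alpha s_1$, so $E(x',s_1)\leq\delta$ and $\Psi(x',s_1)\leq\mu+C\delta r$.

\medskip
\noindent\textbf{Case (b)}. Here $\Lambda^{-1}|p|^2-\Lambda\leq H\leq2\Lambda(1+|p|^2)$. Hence
\[
U=e^{-2\Lambda(w-\mu)/\nu},\qquad V=e^{-(w-\mu)/(\Lambda\nu)}=U^{1/(2\Lambda^2)}
\]
satisfy $U_t-\nu\Delta U\leq CU$ and $V_t-\nu\Delta V\geq-CV$. Both grow at most exponentially in space. Let $\Gamma$ be the heat kernel of $\partial_t-\nu\Delta$. Then
\[
1=U(x_1,t_1)\leq C\int\Gamma(y-x_1,1)\,U(y,t_1-1)\,dy.
\]
By (\ref{ek}), $U(y,t_1-1)\leq e^{Cr^{1/3}(1+|y-x_1|)}$. For a large constant $C'$, the complement of $B=B_{C'r^{1/3}}(x_1)$ therefore contributes at most $1/2$ to the right side. This gives $\int_BU(\cdot,t_1-1)\geq1/C$. On $B$ we have $U(\cdot,t_1-1)\leq e^{Cr^{2/3}}$, so
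\[
\int_BV(y,t_1-1)\,dy\geq e^{-Cr^{2/3}}.
\]
Since $|x'-y|\leq2\delta r$ for $y\in B$, and $\delta r\leq s_1\leq4\delta r$, we obtain for large $r$
\[
V(x',t_1-1+s_1)\geq e^{-Cs_1}\int_B\Gamma(x'-y,s_1)\,V(y,t_1-1)\,dy\geq e^{-C\delta r}.
\]
Taking logarithms finishes the proof.\hfill$\Box$

\end{document}
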